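# The thin part of a Ricci flow

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION

A Ricci flow on a closed $n$-manifold $M$ is a family of Riemannian metrics $g_t$, $0\le t<T$, with $\partial_tg_t=-2\operatorname{Ric}(g_t)$. It is *immortal* if $T=\infty$. At time $t$ the natural unit of length is $\sqrt t$. When no curvature bound is available, collapse at this scale is measured by the pointed Nash entropy $\mathcal N_{x,t}(t/2)$, defined in Chapter I. It replaces the logarithm of the volume ratio of the ball of radius $\sqrt t$ about $x$. As in Bamler's work [Ba3], a number $Y>0$ determines the *thin part* and the *thick part*
$$
M_{\rm thin}(t)=\{x\in M\mid \mathcal N_{x,t}(t/2)<-Y\},\qquad M_{\rm thick}(t)=M-M_{\rm thin}(t).
$$

In dimension 3, the collapsed part of a Ricci flow at large time is a graph manifold. Our aim is a theorem of this kind *in every dimension and with no hypothesis on the curvature*.

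**Definition.** An open set $U\subset M$ is *virtually nilpotent* if, for every base point, the image of $\pi_1(U)$ in $\pi_1(M)$ has a nilpotent subgroup of finite index.

**Theorem 1** (Collapsing Theorem). *For every $n\ge2$ there is $Y=Y(n)$ with the following property. For any Ricci flow on a closed connected $n$-manifold $M$ and any time $t>0$, there is a finite covering of $M$ by virtually nilpotent open sets such that every point lies in at most $n+1$ of them, and every point of $M_{\rm thin}(t)$ lies in at most $n$ of them.*

This value of $Y$ is used from now on.

*Remarks.* (1) The number $n$ is optimal. Let $N$ be a closed oriented hyperbolic manifold of dimension $n-1\geq2$. The product flow on $N\times S^1$ is thin everywhere at large times. A virtually nilpotent covering of multiplicity $n-1$ would restrict to $N$ and force its simplicial volume $\|N\|$ to vanish.

(2) One cannot ask for an F-structure of positive rank. A Ricci-flat $K3$ surface is thin everywhere at large times, and its Euler characteristic is $24$.

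The long-time picture goes back to Hamilton [Ham], who treated 3-dimensional flows with bounded normalized curvature. Perelman [Pe2] removed this hypothesis. His thick part becomes hyperbolic. His thin part is locally collapsed with a lower bound on the sectional curvature, and is therefore a graph manifold ([SY], [KL], [BBBMP]). That lower bound comes from the Hamilton–Ivey estimate, which is special to dimension 3.

For $n\ge4$, flows with two-sided curvature bounds fall under the theory of Cheeger and Gromov [CG], and were studied in [Lot] and [FZZ]. If one assumes $\operatorname{Ric}\ge -C/t$, Gromov's Isolation Theorem [Gro] applies to the time slices. For arbitrary flows, Bamler [Ba3] established one half of the picture: the thick part converges to negative Einstein spaces with singular sets of codimension at least 4. The other half remained open. To our knowledge nothing was known about the topology of the thin part, and it was not excluded that the thick part is eventually empty on, say, a hyperbolic manifold.

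Theorem 1 settles this question. In the next three corollaries, $M$ is a closed connected oriented $n$-manifold which *either has non-zero simplicial volume, or is aspherical with non-zero Euler characteristic*.

**Corollary 1.** *There is $\eta(n)>0$ such that every Ricci flow on $M$ satisfies $\operatorname{vol}_{g_t}M_{\rm thick}(t)\ge\eta\,t^{n/2}$ at every time $t>0$.*

Together with Bamler's structure theory, this gives:

**Corollary 2.** *Let $(g_t)$ be an immortal Ricci flow on $M$ and let $t_i\to\infty$. For suitable base points, a subsequence of the flows $t_i^{-1}g_{t_is}$ converges without collapse. The limit is smooth outside a set of codimension at least 4, and satisfies $\operatorname{Ric}=-g/2s$ on its regular part.*

**Corollary 3.** *There is $c(n)>0$ such that, for every Ricci flow on $M$ and every time $t>0$, some metric $g_s$ with $s\in(t/2,t)$ has a ball of radius $c\sqrt t$ on which $|\operatorname{Rm}|\le 1/(c^2t)$ and the injectivity radius is at least $c\sqrt t$.*

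The proof of Theorem 1 also shows that the thick part carries a definite amount of the topology. Put $v(t)=t^{-n/2}\operatorname{vol}_{g_t}M_{\rm thick}(t)$.

**Theorem 2.** *There is $C=C(n)$ such that, for any Ricci flow on a closed connected oriented $n$-manifold $M$ and any time $t>0$:*

(i) *$\|M\|\le C\,v(t)$;*

(ii) *if $n\ge3$, $M$ is aspherical and $\pi_1(M)$ is word-hyperbolic, then the minimal number of generators of $\pi_1(M)$ and the Betti numbers of $M$ over any field are at most $C\,v(t)$.*

The recent preprint [OAI] proves Gromov's integral scalar curvature inequality. Since the scalar curvature of $g_t$ is at least $-n/2t$, it bounds $\|M\|$ by the *total* normalized volume. Such a bound does not exclude collapse, because a manifold of large volume may be thin everywhere.

An aspherical manifold such as a torus may collapse, but its universal covering cannot.

**Theorem 3.** *For any Ricci flow on a closed aspherical manifold and any time $t>0$, the lifted flow on the universal covering has a point $x$ with $\mathcal N_{x,t}(t/2)\ge-Y$.*

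We follow the method by which Boileau and Porti [BP, Ch. V] treated collapsing cone manifolds, which adapts [Gro, §3.4]. They had no Cheeger–Gromov theory for their spaces, and showed that none is needed. One covers the space by sets with small fundamental group, maps it to the nerve, and lowers the dimension of the image by packing and volume estimates.

In [BP] these estimates come from the Bishop–Gromov inequality, which is not available for a time slice of a Ricci flow. Our main step is to use a different distance: the total variation distance between heat kernels. Its balls satisfy an $n$-dimensional packing estimate, on $M$ and on its universal covering, however collapsed the flow is. The theorem of Breuillard, Green and Tao [BGT] then replaces the Local Soul Theorem of [BP].

The method has two limitations. It gives no geometric model of the thin part, and the constant $Y$ is not explicit.

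Chapter I introduces the distance and states a Packing Theorem and a Covering Theorem. Chapter II deduces all the results above from them. They are proved in Chapters III and IV. Bamler's structure theory is used only for Corollaries 2 and 3.

## CHAPTER I. THE HEAT KERNEL DISTANCE

### 1. Basic definitions

Let $\pi:\widetilde M\to M$ be the universal covering, with group $\Gamma$. Let $X$ be either $M$, or $\widetilde M$ with the lifted flow. In both cases the flow is complete and has bounded geometry on compact time intervals.

For $s<t$, let $p(x,t;y,s)>0$ be the heat kernel of $X$. It solves $\partial_tp=\Delta_{g_t}p$ in $(x,t)$, and
$$
d\nu_{x,t;s}=p(x,t;\cdot,s)\,dg_s
$$
is a probability measure. The *pointed Nash entropy* is
$$
\mathcal N_{x,t}(\tau)=-\int_X\log p(x,t;\cdot,t-\tau)\,d\nu_{x,t;t-\tau}-\frac n2\log(4\pi e\tau).
$$
It is invariant under parabolic rescaling. We use four standard facts; see [Pe1], [HN], and [CTY] for the non-compact case. Here $R$ is the scalar curvature and $0<a<b<t$.

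**(H1)** We have $\nu_{x,t;a}=\int\nu_{z,b;a}\,d\nu_{x,t;b}(z)$. The projection $\pi$ sends the measures $\nu$ of $\widetilde M$ to those of $M$.

**(H2)** We have $R(\cdot,s)\ge-n/2s$. Since $\frac d{ds}\int u\,dg_s=-\int Ru\,dg_s$ for a heat kernel $u$, it follows that
$$
\int_Xp(z,b;y,a)\,dg_b(z)\le(b/a)^{n/2}.
$$

**(H3)** (Perelman) With $p=p(x,t;\cdot,t-\tau)$,
$$
\frac{d}{d\tau}\mathcal N_{x,t}(\tau)=\int\big(|\nabla\log p|^2+R\big)\,d\nu_{x,t;t-\tau}-\frac n{2\tau}\le0 .
$$

**(H4)** Let $\phi\in C_c^\infty(X)$ and $u(z,b)=\int\phi\,d\nu_{z,b;a}$. Then
$$
2(b-a)\,|\nabla u|^2(z,b)\ \le\ \operatorname{Var}_{\nu_{z,b;a}}(\phi)\ \le\ 2(b-a)\int|\nabla\phi|^2\,d\nu_{z,b;a}.
$$

We recall why (H4) holds. Put $E(s)=\int|\nabla u|^2d\nu_{z,b;s}$. Since $(\partial_s-\Delta)u^2=-2|\nabla u|^2$, the variance equals $2\int_a^bE(s)\,ds$. Since $(\partial_s-\Delta)|\nabla u|^2=-2|\nabla^2u|^2$, the function $E$ is non-increasing.

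The right-hand inequality is the Poincaré inequality of Hein and Naber. By truncation it holds for every smooth $\phi$ for which its right side is finite.

### 2. Packing and covering

All our statements are scale invariant, so we take $t=1$. We abbreviate
$$
\mathcal N(x)=\mathcal N_{x,1}(1/2),\qquad \mu_{z,b}=\nu_{z,b;1/2}\quad(1/2<b\le1).
$$
For probability measures, $\|\mu-\mu'\|=\sup_A|\mu(A)-\mu'(A)|$. This is half the $L^1$-distance between the densities.

**Definition.** The *heat kernel distance* on $X$ is $d(x,y)=\|\mu_{x,1}-\mu_{y,1}\|$.

**Definition.** Let $(X,g)$ be a complete Riemannian $n$-manifold and $P\ge1$. A pseudo-distance $d$ on $X$ is *$P$-admissible* if:

1. $d\le\operatorname{dist}_g$;
2. $\operatorname{dist}_g$ is bounded on the set of pairs with $d\le1/2$;
3. for $0<\lambda\le1$, a set whose mutual $d$-distances lie in $[\lambda,1/4]$ has at most $P\lambda^{-n}$ points.

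No constant below depends on the bound in (2). The notation $B(x,r)$ always refers to an open ball for $d$.

**Theorem A** (Packing Theorem). *There are constants $P(n)$ and $C_0(n)$ such that the heat kernel distance on $(\widetilde M,g_1)$ is $\Gamma$-invariant and $P$-admissible. Moreover, for every $x\in\widetilde M$,*
$$
\operatorname{vol}_{g_1}B(x,\tfrac12)\le C_0\,e^{\mathcal N(x)},\qquad \operatorname{vol}_{g_1}\pi\big(B(x,\tfrac12)\big)\le C_0\,e^{\mathcal N(\pi x)} .
$$
*The first entropy is computed in $\widetilde M$ and the second in $M$.*

A map $f$ to the nerve of a covering $(V_i)$ is *subordinate* if its $i$-th barycentric coordinate vanishes outside $V_i$, for every $i$.

**Theorem B** (Covering Theorem). *Given $n$ and $P$, there are $\varepsilon\in(0,1/64]$, $\eta>0$ and $\Lambda<\infty$ with the following property. Let $d$ be $P$-admissible on $(X,g)$. Let a group $\Gamma$, possibly trivial, act freely and properly discontinuously on $X$, preserving $g$ and $d$. Then there are points $x_i\in X$, at mutual $d$-distance at least $\varepsilon$, such that the images $V_i$ of the balls $B(x_i,2\varepsilon)$ cover $X/\Gamma$ and:*

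(i) *each $V_i$ meets at most $\Lambda$ of the sets $V_j$;*

(ii) *the group $\Gamma_i$ generated by $\{\gamma\in\Gamma\mid d(x_i,\gamma x_i)\le4\varepsilon\}$ is virtually nilpotent;*

(iii) *there is a continuous subordinate map $f:X/\Gamma\to K^{(n)}$ to the $n$-skeleton of the nerve, which is $\Lambda$-Lipschitz for $g$ on the preimage of each open $n$-simplex;*

(iv) *if the image of $f$ meets an open $n$-simplex, then $\operatorname{vol}_gV_i\ge\eta$ for each of its vertices $i$.*

## CHAPTER II. PROOF OF THE COLLAPSING THEOREM AND OF ITS CONSEQUENCES

Theorems A and B are assumed throughout this chapter. We apply Theorem B with $P=P(n)$, and we fix $Y>0$ with $C_0e^{-Y}\le\eta$.

### 1. Proof of Theorem 1

Apply Theorem B to $(\widetilde M,g_1)$, the heat kernel distance and $\Gamma=\pi_1(M)$. The covering $(V_i)$ of $M$ is finite, by (i) and compactness. Put $\widetilde V_i=\Gamma_i\cdot B(x_i,2\varepsilon)$.

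**Lemma 1.1.** *The set $\pi^{-1}(V_i)$ is the disjoint union of the open sets $\gamma\widetilde V_i$, for $\gamma\in\Gamma/\Gamma_i$. In particular $V_i$ is virtually nilpotent.*

*Proof.* If $\gamma\widetilde V_i$ meets $\widetilde V_i$, then $d(x_i,\alpha^{-1}\gamma\beta x_i)<4\varepsilon$ for some $\alpha,\beta\in\Gamma_i$. Hence $\gamma\in\Gamma_i$. A lift of a loop in $V_i$ therefore stays in one translate of $\widetilde V_i$, and the loop belongs to the corresponding conjugate of $\Gamma_i$. ∎

**Lemma 1.2.** *If $\operatorname{vol}V_i\ge\eta$, then $V_i\subset M_{\rm thick}(1)$. Hence the preimage under $f$ of every open $n$-simplex is contained in the thick part.*

*Proof.* A point of $V_i$ has a lift $x\in B(x_i,2\varepsilon)$, and $V_i\subset\pi(B(x,4\varepsilon))$. Theorem A gives $\eta\le C_0e^{\mathcal N(\pi x)}$, so $\mathcal N(\pi x)\ge-Y$. The second assertion follows from (iv), because $f$ is subordinate. ∎

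*Proof of Theorem 1.* Let $U_i\subset V_i$ be the open set where the $i$-th coordinate of $f$ is positive. These sets cover $M$, and they are virtually nilpotent by Lemma 1.1. A point lies in at most $n+1$ of them. If it lies in $n+1$, its image is in an open $n$-simplex, so it is thick by Lemma 1.2. ∎

### 2. The fundamental cycle in the nerve

In this section $M$ is oriented. The sets $\gamma\widetilde V_i$ form a covering of $\widetilde M$, indexed by
$$
\mathcal V=\bigsqcup_i\Gamma/\Gamma_i .
$$
It is locally finite by property (2) of $d$. Let $\widetilde K$ be the $n$-skeleton of its nerve.

By Lemma 1.1, the vertices of a simplex of $\widetilde K$ have distinct indices $i$. An ordering of these indices thus orders every simplex, in a $\Gamma$-invariant way. The quotient $\widehat K=\widetilde K/\Gamma$ is a cell complex whose cells are ordered simplices. All stabilizers in $\widetilde K$ are virtually nilpotent.

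The map $f$ lifts to a continuous equivariant map $\tilde f:\widetilde M\to\widetilde K$. At a point $x$, the $i$-th coordinate of $f(\pi x)$, when it is positive, is assigned to the unique translate of $\widetilde V_i$ containing $x$. Let $\hat f:M\to\widehat K$ be the quotient map. Write
$$
\hat f_*[M]=\sum_\sigma m_\sigma\,\sigma,\qquad m=\sum_\sigma|m_\sigma|,
$$
where $\sigma$ runs over the $n$-cells of $\widehat K$ and $m_\sigma\in\mathbb Z$. Theorem 2 follows from the next three propositions.

**Proposition 2.1.** *We have $m\le\Lambda^n\,v(1)/\operatorname{vol}(\Delta^n)$, where $\Delta^n$ is the standard simplex.*

*Proof.* The integer $m_\sigma$ is the degree of $\hat f$ over the open cell $\sigma$. On $\hat f^{-1}(\sigma)$, the maps $\hat f$ and $f$ have the same barycentric coordinates. By (iii) and the area formula,
$$
|m_\sigma|\operatorname{vol}(\Delta^n)\le\Lambda^n\operatorname{vol}\hat f^{-1}(\sigma).
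$$
These preimages are disjoint, and they lie in the thick part by Lemma 1.2. ∎

**Proposition 2.2.** *We have $\|M\|\le m$.*

*Proof.* We use the following results on bounded cohomology ([Gro], [Fri]).

- The number $\|M\|$ is the supremum of $\langle\beta,[M]\rangle$ over the classes $\beta\in H_b^n(\Gamma;\mathbb R)$ of norm less than 1.
- Let $\Gamma$ act on a set $\mathcal V$ with amenable stabilizers. An orbit map $\Gamma\to\mathcal V$ identifies the cohomology of the complex of bounded invariant functions on $\mathcal V^{*+1}$ isometrically with $H_b^*(\Gamma;\mathbb R)$.

So a class $\beta$ of norm less than 1 is represented by an invariant cocycle $c:\mathcal V^{n+1}\to[-1,1]$. Evaluating $c$ on ordered simplices gives a cellular cocycle on $\widehat K$.

Triangulate $M$. There are two equivariant chain maps, preserving the augmentation, from the chains of $\widetilde M$ to $\mathbb R[\mathcal V^{*+1}]$. One passes through $\mathbb R[\Gamma^{*+1}]$. The other is induced by a cellular approximation of $\tilde f$. The source is free over $\Gamma$ and the target is acyclic, so they are equivariantly homotopic. Therefore
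$$
\langle\beta,[M]\rangle=\sum_\sigma m_\sigma c(\sigma)\le m. \qquad ∎
$$

**Proposition 2.3.** *Under the hypotheses of Theorem 2 (ii), the group $\Gamma$ is generated by $(n+1)m$ elements, and $b_k(M;\mathbb F)\le(n+1)m$ for every $k$ and every field $\mathbb F$.*

*Proof.* The group $\Gamma$ is torsion-free and hyperbolic. Hence its virtually nilpotent subgroups are cyclic. Each non-trivial cyclic subgroup lies in a unique maximal one, and the maximal ones are malnormal.

For each conjugacy class of maximal cyclic subgroups choose a representative $Z$ and a cellular $Z$-equivariant map $\mathbb R\to\widetilde M$. Attach a cone along this map and along each of its translates by $\Gamma/Z$. The resulting $\Gamma$-complex $E$ is contractible, and every non-trivial cyclic subgroup fixes exactly one point of it.

Thus $E$ is a classifying space for the family of cyclic subgroups [Lüc]. This means that every $\Gamma$-complex with cyclic stabilizers has an equivariant map to $E$, unique up to equivariant homotopy. We obtain $h:\widetilde K\to E$ such that $h\circ\tilde f$ is equivariantly homotopic to the inclusion of $\widetilde M$.

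For any subgroup $H\subset\Gamma$, the space $E/H$ is obtained from $\widetilde M/H$ by attaching cones on circles and on lines. So the pair $(E/H,\widetilde M/H)$ has homology and cohomology only in degree 2. Since $n\geq3$, it follows that:

(a) $H_n(\widetilde M/H;\mathbb Z)\to H_n(E/H;\mathbb Z)$ is an isomorphism;

(b) $H^k(E/\Gamma;\mathbb F)\to H^k(M;\mathbb F)$ is onto for $k\ge2$.

*Generators.* Lift each cell $\sigma$ with $m_\sigma\ne0$ to a simplex $\tilde\sigma$ of $\widetilde K$. These lifts have at most $(n+1)m$ faces of dimension $n-1$. For each such face, choose an element of $\Gamma$ carrying it to a fixed representative of its orbit. Let $H$ be the group generated by these elements.

Two of these faces that are identified in $\widehat K$ are already identified in $\widetilde K/H$. Hence $\sum m_\sigma\tilde\sigma$ is a cycle in $\widetilde K/H$. By (a), its image under $h$ defines a class in $H_n(\widetilde M/H;\mathbb Z)$ which projects to $[M]$. The covering $\widetilde M/H\to M$ is therefore finite of degree one, and $H=\Gamma$.

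This also bounds $b_1=b_{n-1}$. It shows that $m\ge1$, which takes care of $b_0$ and $b_n$.

*The other Betti numbers.* Let $2\le k\le n-2$. By (b), every class of degree $k$ or $n-k$ on $M$ is pulled back from $\widehat K$. For cellular cocycles $\alpha,\beta$ of these degrees,
$$
\langle\hat f^*\alpha\cup\hat f^*\beta,[M]\rangle=\sum_\sigma m_\sigma\,\alpha(\text{front face of }\sigma)\,\beta(\text{back face of }\sigma).
$$
This bilinear form has rank at most $m$. By Poincaré duality its rank is $b_k(M;\mathbb F)$. ∎

*Remark.* If $g$ is any metric on $M$ with $\operatorname{Ric}\ge-(n-1)$, the Riemannian distance of $\widetilde M$ is admissible, by the Bishop–Gromov inequality. The same proofs then bound the invariants of Theorem 2 (ii) by $C(n)\operatorname{vol}(M,g)$. Bounds of this type are proved in [BGS] for the Betti numbers of negatively curved metrics, and in [Gel] for the number of generators of lattices.

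### 3. Proof of Theorem 3

Suppose that $\mathcal N<-Y$ everywhere on $\widetilde M$. Apply Theorem B to $\widetilde M$ with the trivial group. By Theorem A, every $V_i$ has volume less than $\eta$. By (iv), the map $f$ takes values in the locally finite complex $K^{(n-1)}$. The sets $V_i$ have uniformly bounded Riemannian diameter, so $f$ is proper.

The manifold $\widetilde M$ is uniformly contractible. So the assignment $i\mapsto x_i$ extends, one skeleton at a time, to a map $h:K^{(n-1)}\to\widetilde M$ under which simplices have uniformly bounded images. This map is proper, because the points $x_i$ are $\varepsilon$-separated for $g_1$.

The composition $h\circ f$ is at bounded distance from the identity. By uniform contractibility it is properly homotopic to the identity. Hence the identity of $H^n_c(\widetilde M;\mathbb Z)\cong\mathbb Z$ factors through $H_c^n(K^{(n-1)};\mathbb Z)=0$, a contradiction. ∎

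### 4. Proof of the corollaries

*Proof of Corollary 1.* Suppose that a closed oriented $n$-manifold has an open covering of multiplicity at most $n$ by sets whose fundamental groups have amenable image. Then its simplicial volume vanishes [Gro, §3.1]. If it is aspherical, then its $L^2$-Betti numbers vanish [Sau], and hence so does its Euler characteristic.

Thus some point of $M$ lies in $n+1$ of the sets $U_i$. By (iv), some $V_i$ has volume at least $\eta$. This set is thick by Lemma 1.2. ∎

For the other two corollaries we quote:

**Theorem 4.1** (Bamler [Ba2], [Ba3]). *Let $(M_i,g_{i,s})_{s\in[0,1]}$ be Ricci flows on closed $n$-manifolds, and let $x_i\in M_i$ be points with $\mathcal N_{x_i,1}(1/2)$ bounded below. A subsequence of these flows, based at $(x_i,1)$, $\mathbb F$-converges to a metric flow. Over $(0,1)$ the limit has a dense open regular part, which is a smooth Ricci flow spacetime with $n$-dimensional slices, and on which the convergence is smooth. Its complement has parabolic codimension at least 4.*

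*Proof of Corollary 2.* By Corollary 1 we can choose $x_i\in M_{\rm thick}(t_i)$, and Theorem 4.1 applies to the rescaled flows. That the limit is Einstein is shown in [Ba3]; here is a short argument. By (H2),
$$
\frac d{ds}\big(s^{-n/2}\operatorname{vol}_{g_s}M\big)=-s^{-n/2}\int_M\Big(R+\frac n{2s}\Big)dg_s\le0 .
$$
So for every $a\in(0,1)$, the integral of the right side over $[at_i,t_i]$ tends to zero. This integral is scale invariant. Hence $R=-n/2s$ on the regular part of the limit. The equation $\partial_sR=\Delta R+2|\operatorname{Ric}|^2$ then gives $|\operatorname{Ric}|^2=R^2/n$, so $\operatorname{Ric}=-g/2s$. ∎

*Proof of Corollary 3.* Otherwise there are counterexamples with $t=1$ and $c=1/i$. Each has a thick point by Corollary 1. The limit given by Theorem 4.1 has a regular point at some time in $(1/2,1)$. Smooth convergence near this point gives the required ball, with a constant independent of $i$. This is a contradiction. ∎

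## CHAPTER III. A PACKING THEOREM FOR HEAT KERNELS

This chapter contains the proof of Theorem A. We count points by comparing volumes at a slightly earlier time. This idea, and the variance bound in Lemma 1.1, come from Bamler [Ba1], who works with the Wasserstein distance. With total variation the argument needs only (H1)–(H4).

As before, $X$ is $M$ or $\widetilde M$. The constants $c_j$ and $C_j$ depend only on $n$.

### 1. Two volume estimates

The first lemma says that a heat kernel is spread over a volume given by its entropy.

**Lemma 1.1.** *Let $x\in X$, $0<\tau\le1/2$ and $s=1-\tau$. Put $\nu=\nu_{x,1;s}$ and $w=\tau^{n/2}\exp\mathcal N_{x,1}(\tau)$.*

(i) *There is a set $A$ with $\nu(A)\ge7/8$ and $\operatorname{vol}_{g_s}A\le C_1w$.*

(ii) *Every set $G$ with $\nu(G)\ge1/2$ satisfies $\operatorname{vol}_{g_s}G\ge c_1w$.*

*Proof.* Write $p=p(x,1;\cdot,s)$ and $H=-\int\log p\,d\nu$, so that $e^H=(4\pi e)^{n/2}w$. By (H4), (H3) and (H2),
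$$
\operatorname{Var}_\nu(\log p)\le2\tau\int|\nabla\log p|^2d\nu\le2\tau\Big(\frac n{2\tau}+\frac n{2s}\Big)\le2n .
$$
Let $\ell=4\sqrt n$ and $A=\{e^{-H-\ell}\le p\le e^{-H+\ell}\}$. Chebyshev's inequality gives $\nu(A)\ge7/8$.

Assertion (i) follows from $1\ge\nu(A)\ge e^{-H-\ell}\operatorname{vol}A$. Assertion (ii) follows from $3/8\le\nu(G\cap A)\le e^{-H+\ell}\operatorname{vol}G$. ∎

**Lemma 1.2.** *For $x\in X$ and $1/2<b\le1$, the set*
$$
S_b(x)=\{z\in X\mid\|\mu_{z,b}-\mu_{x,1}\|\le1/2\}
$$
*satisfies $\operatorname{vol}_{g_b}S_b(x)\le C_0\,e^{\mathcal N(x)}$.*

*Proof.* Take $A$ from Lemma 1.1 with $\tau=1/2$. For $z\in S_b(x)$ we have $\mu_{z,b}(A)\ge3/8$. By (H2),
$$
\tfrac38\operatorname{vol}_{g_b}S_b(x)\le\int_A\int_Xp(z,b;y,\tfrac12)\,dg_b(z)\,dg_{1/2}(y)\le2^{n/2}\operatorname{vol}_{g_{1/2}}A\le C_1e^{\mathcal N(x)} .\qquad ∎
$$

### 2. Concentration

**Lemma 2.1.** *Let $x\in X$, $0<\delta\le1/4$, $b=1-\delta$ and $\nu=\nu_{x,1;b}$. Then*
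$$
\int\|\mu_{z,b}-\mu_{x,1}\|\,d\nu(z)\le\sqrt{2n\delta}.
$$

*Proof.* Write $p_z=p(z,b;\cdot,1/2)$, and let $e$ be a $g_b$-unit vector at $z$. Since $b-1/2\ge1/4$, the left inequality of (H4) gives
$$
\Big(\int\phi\;\partial_e\log p_z\;d\mu_{z,b}\Big)^2\le2\int\phi^2\,d\mu_{z,b}
$$
for all $\phi\in C_c^\infty(X)$. By duality, $\int(\partial_e\log p_z)^2d\mu_{z,b}\le2$. Summing over an orthonormal basis, we get
$$
\int|\nabla_z\sqrt{p_z(y)}|^2\,dg_{1/2}(y)\le n/2 .
$$
Apply the Poincaré inequality for $\nu$ to the function $z\mapsto\sqrt{p_z(y)}$, and integrate in $y$. This yields
$$
\iint\|\sqrt{p_z}-\sqrt{p_{z'}}\|_{L^2}^2\,d\nu(z)\,d\nu(z')\le2\cdot2\delta\cdot\frac n2=2n\delta .
$$
By the Cauchy–Schwarz inequality, $\|\mu_{z,b}-\mu_{z',b}\|\le\|\sqrt{p_z}-\sqrt{p_{z'}}\|_{L^2}$. By (H1),
$$
\|\mu_{z,b}-\mu_{x,1}\|\le\int\|\mu_{z,b}-\mu_{z',b}\|\,d\nu(z').
$$
Integrating in $z$ and using Cauchy–Schwarz once more proves the lemma. ∎

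### 3. Proof of the Packing Theorem

The $\Gamma$-invariance of $d$ is clear. We check the three properties of admissibility, and then the volume bounds.

*Property (1).* Let $\phi\in C_c^\infty(\widetilde M)$ take values in $[0,1]$. Its variance is at most $1/4$. By (H4), the function $x\mapsto\int\phi\,d\mu_{x,1}$ is $\frac12$-Lipschitz for $g_1$. Taking the supremum over $\phi$ gives $d\le\frac12\operatorname{dist}_{g_1}$.

*Property (2).* By (1), the measures $\mu_{x,1}$, with $x$ in a compact fundamental domain, form a compact family. Hence there is $D$ such that, for all $x\in\widetilde M$, the measure $\mu_{x,1}$ gives mass more than $3/4$ to the $g_1$-ball of radius $D$ about $x$. If $\operatorname{dist}_{g_1}(x,y)>2D$, the two balls are disjoint, and $d(x,y)>1/2$.

*Property (3).* Let $x_1,\dots,x_k$ have mutual distances in $[\lambda,1/4]$. We may assume $k\ge2$, so $\lambda\le1/4$. Number the points so that $\mathcal N(x_1)$ is the smallest of the $\mathcal N(x_j)$. Put
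$$
\delta=\frac{\lambda^2}{32n},\qquad b=1-\delta,\qquad G_j=\{z\mid\|\mu_{z,b}-\mu_{x_j,1}\|<\lambda/2\}.
$$
By the triangle inequality, the sets $G_j$ are disjoint and contained in $S_b(x_1)$.

Since $\sqrt{2n\delta}=\lambda/4$, Lemma 2.1 and Markov's inequality give $\nu_{x_j,1;b}(G_j)\ge1/2$. By Lemma 1.1 (ii) and the monotonicity (H3),
$$
\operatorname{vol}_{g_b}G_j\ge c_1\delta^{n/2}\exp\mathcal N_{x_j,1}(\delta)\ge c_1\delta^{n/2}e^{\mathcal N(x_j)}\ge c_1\delta^{n/2}e^{\mathcal N(x_1)} .
$$
Lemma 1.2 now gives
$$
k\,c_1\delta^{n/2}e^{\mathcal N(x_1)}\le C_0\,e^{\mathcal N(x_1)}.
$$
The entropy cancels, and $k\le P(n)\lambda^{-n}$.

*The volume bounds.* The first one is Lemma 1.2 on $\widetilde M$, with $b=1$. Pushing measures forward does not increase their total variation distance. So by (H1), the set $\pi(B(x,1/2))$ is contained in the set $S_1(\pi x)$ of $M$. The second bound is then Lemma 1.2 on $M$. ∎

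## CHAPTER IV. COVERINGS AND THEIR NERVES

In this chapter we prove Theorem B. The Ricci flow plays no further role, and a *uniform* constant is one that depends only on $n$ and $P$.

### 1. The local groups

We use the following result.

**Theorem 1.1** (Breuillard–Green–Tao [BGT, Cor. 11.2]). *For every $Q\ge1$ there is an integer $q\geq1$ with the following property. Let $G$ be generated by a finite symmetric set $S$ containing $1$. If $G$ has a finite subset $A$ with $S^q\subset A$ and $|A^2|\le Q|A|$, then $G$ is virtually nilpotent.*

Take $Q=16^nP$ and put $\varepsilon=1/(64q)$. The next lemma is the generalized Margulis lemma of [BGT], in the form we need. It gives assertion (ii) of Theorem B.

**Lemma 1.2.** *For every $x\in X$, the set $S=\{\gamma\in\Gamma\mid d(x,\gamma x)\le4\varepsilon\}$ generates a virtually nilpotent group $G$.*

*Proof.* Let $A=\{\gamma\in G\mid d(x,\gamma x)\le1/16\}$. The sets $S$ and $A$ are finite by property (2), and $S^q\subset A$.

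The set $A^2x$ has $d$-diameter at most $1/4$. Choose a maximal $\frac1{16}$-separated subset $\{\gamma_jx\}$ of it. By property (3) it has at most $Q$ points. By maximality, $A^2\subset\bigcup_j\gamma_jA$. Hence $|A^2|\le Q|A|$, and Theorem 1.1 applies. ∎

### 2. A Lipschitz map to the $n$-skeleton

This section and the next follow [BP, Ch. V, §3], with property (3) in place of the Bishop–Gromov inequality.

Give $X/\Gamma$ the pseudo-distance $\bar d(\bar x,\bar y)=\inf_\gamma d(x,\gamma y)$. It is at most the Riemannian distance. By lifting points to $X$, property (3) gives:

$(*)$ *a $\lambda$-separated subset of a $\bar d$-ball of radius $1/8$ has at most $P\lambda^{-n}$ points, for $0<\lambda\le1$.*

Choose a maximal $\varepsilon$-separated set $\{\bar x_i\}$ in $X/\Gamma$, and lifts $x_i$. Then $V_i$ is the open $\bar d$-ball of radius $2\varepsilon$ about $\bar x_i$. If $V_j$ meets $V_i$, then $\bar d(\bar x_i,\bar x_j)<4\varepsilon$. By $(*)$, there are at most $N_0=P\varepsilon^{-n}$ such indices $j$. This proves assertion (i), and shows that the nerve $K$ has dimension less than $N_0$.

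We give $K$ the $\ell^1$-distance of barycentric coordinates, and each simplex its Euclidean volume. The $\ell^1$-distance is at least the Euclidean one, so Lipschitz bounds for it give the usual bounds on volumes.

**Lemma 2.1.** *There is a subordinate map $X/\Gamma\to K$ which is uniformly Lipschitz for $\bar d$.*

*Proof.* The functions $\phi_i=\max\{0,\frac32\varepsilon-\bar d(\cdot,\bar x_i)\}$ are 1-Lipschitz. At each point, at most $N_0$ of them are non-zero. Their sum is at least $\varepsilon/2$, by maximality of $\{\bar x_i\}$. The map with coordinates $\phi_i/\sum_j\phi_j$ is therefore $(8N_0/\varepsilon)$-Lipschitz. ∎

**Lemma 2.2.** *Let $k>n$, and let $F:X/\Gamma\to K^{(k)}$ be subordinate and $L$-Lipschitz for $\bar d$. Then there is a subordinate map to $K^{(k-1)}$ whose Lipschitz constant for $\bar d$ depends only on $k$, $L$, $n$ and $P$.*

*Proof.* Let $\Delta$ be a $k$-simplex and $i$ one of its vertices. Let $\frac12\Delta$ be the concentric simplex of half the size.

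The preimage of the interior of $\Delta$ lies in $V_i$. By $(*)$, the set $V_i$ is covered by $P\lambda^{-n}$ balls of radius $\lambda$. Hence the points of $\Delta$ within distance $\lambda$ of $F(V_i)$ fill a volume at most
$$
C(k)\,P\,(L+1)^k\lambda^{k-n}.
$$
Since $k>n$, we can fix $\lambda=\lambda(k,L,n,P)$ so that this is less than the volume of $\frac12\Delta$. We also take $\lambda$ less than the distance from $\frac12\Delta$ to $\partial\Delta$. There is then a point $z_\Delta\in\frac12\Delta$ whose open $\lambda$-ball in $\Delta$ misses both $\partial\Delta$ and the image of $F$.

Remove these balls from $K^{(k)}$. On what remains, let $\rho$ be the radial retraction from $z_\Delta$ in each $k$-simplex, and the identity on $K^{(k-1)}$. It sends each closed simplex into itself, so $\rho\circ F$ is subordinate. On each closed simplex, $\rho$ is $L_1$-Lipschitz, where $L_1\geq1$ depends only on $k$ and $\lambda$.

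It remains to compare two points $u,u'$ that are not interior to the same $k$-simplex. If $\|u-u'\|_1=2$ there is nothing to prove, as $K$ has diameter at most 2. Otherwise let $r$ be the coordinatewise minimum of $u$ and $u'$, normalized to have sum 1. Then $\|u-r\|_1$ and $\|u'-r\|_1$ are at most $\|u-u'\|_1$. Moreover $r$ lies in a common face, of dimension less than $k$, of the simplices carrying $u$ and $u'$. Hence
$$
\|\rho(u)-\rho(u')\|_1\le2L_1\|u-u'\|_1 .\qquad ∎
$$

Start from Lemma 2.1 and apply Lemma 2.2 at most $N_0$ times. We obtain a subordinate map $F_n:X/\Gamma\to K^{(n)}$ with a uniform Lipschitz constant $\Lambda\ge N_0$ for $\bar d$. It is then also $\Lambda$-Lipschitz for the Riemannian distance.

### 3. Removing the thin simplices

Put $\eta=\operatorname{vol}(\Delta^n)/\Lambda^n$. Call an $n$-simplex $\Delta$ of $K$ *thin* if it has a vertex $i$ with $\operatorname{vol}_gV_i<\eta$.

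The image of $F_n$ meets the interior of a thin simplex in a subset of $F_n(V_i)$. This subset has volume at most
$$
\Lambda^n\operatorname{vol}_gV_i<\operatorname{vol}(\Delta).
$$
So the image misses an interior point of every thin simplex.

Retract each thin simplex radially from such a point onto its boundary, and let $f$ be the composition of $F_n$ with these retractions. The map $f$ is continuous and subordinate. Its image meets the interior of no thin simplex, which is assertion (iv). On the preimage of any other open $n$-simplex it coincides with $F_n$, which gives assertion (iii). Theorem B is proved. ∎
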